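# POWERS OF DIVISORS ON GENERIC ABELIAN VARIETIES: A CONJECTURE OF VOISIN

Claude

*Autonomous unpublished manuscript*

## 0. Introduction.

**(0.1)** Let $A$ be a complex abelian variety of dimension $g$, and let $CH^\bullet(A)$ be its Chow ring with rational coefficients. A class $D\in \mathrm{Pic}^0(A)$ is homologically trivial, so cohomology says nothing about its powers. One always has $D^{g+1}=0$, while $D^g\neq 0$ for very general $D$, see [Bl], [Be1]. Put
$$N_k(A)=\{D\in \mathrm{Pic}^0(A)\ ;\ D^k=0 \text{ in } CH^k(A)\}.$$
This set contains all the torsion points.

C. Voisin [V1] showed that $N_k(A)$ is a countable union of subvarieties of dimension at most $k-1$, and that it is countable if $A$ is very general and $g\ge 2k-1$. This leaves open what the isolated points are. In [V2] she proved that $N_2(A)$ is the torsion subgroup when $A$ is very general of dimension $g\geq 4$, or is a very general Jacobian of genus 4. There she also proposed the following.

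**(0.1.1) Conjecture.** *If $A$ is very general of dimension $g\ge 2k$, then every divisor class $D$ with $D^k=0$ in $CH^k(A)$ is torsion.*

**(0.2)** We prove this conjecture, with $2k$ replaced by $k+\sqrt{2k}$. The argument applies to any polynomial relation between divisors, and it needs only that $A$ depends on enough parameters.

Let $t(A)$ be the least transcendence degree over $\mathbb Q$ of an algebraically closed field of definition of $A$. Define $t(A,D)$ similarly for a pair. Call $A$ *Hodge generic* if its Mumford–Tate group is $GSp_{2g}$. For $1\le k\le g$ and $r\ge 1$ put
$$c(g,k,r)=k(g+r)-\frac{k(k-1)}2 .$$

**(0.2.1) Theorem.** *Let $A$ be Hodge generic of dimension $g$, with $t(A)\ge c(g,k,r)$. If $D_1,\dots,D_r\in CH^1(A)$ are linearly independent, then the monomials of degree $k$ in the $D_j$ are linearly independent in $CH^k(A)$.*

For a single divisor one may also count the parameters of the divisor.

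**(0.2.2) Theorem.** *Let $A$ be Hodge generic of dimension $g\geq k$, and let $D\in N_k(A)$ be non-torsion. Then $t(A,D)<c(g,k,1)$.*

A very general abelian variety, with a polarization of any type, is Hodge generic and has $t(A)=g(g+1)/2$. For it we obtain:

**(0.2.3) Corollary.** *Let $A$ be very general of dimension $g=k+h$, with $h\ge 0$.*

*(a) If $h(h+1)\ge 2k$, then $D^k\ne0$ for every non-torsion $D\in\mathrm{Pic}(A)$. In particular, Conjecture 0.1.1 is true.*

*(b) An irreducible subvariety of $N_k(A)$, other than a torsion point, has dimension at most $k-1-h(h+1)/2$.*

*(c) If $h(h+1)\geq 2k^2$, then any product of $k$ non-torsion divisor classes is nonzero.*

Theorem 0.2.1 also extends Voisin's result on Jacobians to every genus $g\ge4$, and it gives an analogue for cubes on Prym varieties, see (3.3).

**(0.3)** We specialize $A$ to varieties isogenous to a product $B\times B'$ with $\dim B=k$, and restrict the relation to $B$. This device is due to Pirola [P], and it was developed in [AP], [V1], [M]. Here we fix $B$ and let $B'$ move. The point is that the restricted divisors then fill an *open* subset of $\mathrm{Pic}^0(B)^r$, where a Mumford-type argument excludes any relation. The number $c(g,k,r)$ counts the conditions needed to split off a given $B$ and to prescribe $r$ points on it.

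We prove that these conditions are independent by applying Gao's mixed Ax–Schanuel theorem [G1] to a splitting defined over $\mathbb R$, and then approximating this splitting by a rational one. Such approximation appears in [CP]. Ax–Schanuel theorems were used in a similar way for the rank of the Betti map [ACZ], [G2] and for the density of typical Hodge loci [ES], [KU].

**(0.4)** For $k=2$, Theorem 0.2.2 and Corollary 0.2.3(a) are optimal, see (3.4). For $k\ge3$ we do not determine the least dimension from which on (a) holds. It lies between $k$ and $\lceil k+\sqrt{2k}\,\rceil$, so our bound is asymptotically optimal.

## 1. Relations between divisors and holomorphic forms.

### (1.1) Conventions

Varieties are complex, and Chow groups have rational coefficients. We write $\widehat A$ for the dual of an abelian variety $A$. A point $x\in A$ defines a class $D_x\in\mathrm{Pic}^0(\widehat A)$, the fiber of the Poincaré bundle. The map $x\mapsto D_x$ is a group isomorphism, and for a homomorphism $f:A\to B$ we have
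$$\widehat f^{\,*}D_x=D_{f(x)}. \tag{1.1.1}$$

In Sections 1 and 2 we fix a nonzero homogeneous polynomial of degree $k\le g$,
$$P=\sum_{j_1,\dots,j_k}P_{j_1\dots j_k}X_{j_1}\cdots X_{j_k}\in\mathbb Q[X_1,\dots,X_r],$$
written with symmetric coefficients. We put $c=c(g,k,r)$. For $x=(x_1,\dots,x_r)\in A^r$ we write $P(D_x)=P(D_{x_1},\dots,D_{x_r})\in CH^k(\widehat A)$.

### (1.2) Reminder on families of cycles

Let $\mathcal X\to T$ be a smooth projective morphism of smooth irreducible varieties, and let $\Gamma\in CH^k(\mathcal X)$. We use two standard facts, see [BS] and [V3, §3.1].

(1.2.1) The set of $s\in T$ such that $\Gamma_s=0$ is a countable union of closed subvarieties.

(1.2.2) If $\Gamma_s=0$ for all $s$, then $\Gamma$ vanishes over a dense open subset of $T$.

### (1.3) The forms attached to a relation

Let $B$ be an abelian variety. For holomorphic 1-forms $\alpha_1,\dots,\alpha_k$ on $B$ define a $k$-form on $B^r$ by
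$$\Omega_P(\alpha_1,\dots,\alpha_k)=\sum P_{j_1\dots j_k}\ \mathrm{pr}_{j_1}^*\alpha_1\wedge\dots\wedge \mathrm{pr}_{j_k}^*\alpha_k .$$
It is alternating in the $\alpha_i$, because the coefficients of $P$ are symmetric. The next lemma is a form of Mumford's theorem. For $r=1$ it gives the dimension bound of [V1].

**(1.3.1) Lemma.** *Let $Y\subset B^r$ be an irreducible subvariety such that $P(D_y)=0$ for all $y\in Y$. Then all the forms $\Omega_P(\alpha_1,\dots,\alpha_k)$ vanish on the smooth locus of $Y$.*

*Proof:* Let $q:\widetilde Y\to B^r$ be a resolution of the closure of $Y$. Let $L_j\in CH^1(\widetilde Y\times\widehat B)$ be the pullback of the Poincaré class along $\mathrm{pr}_j\circ q$, and put $\Gamma=P(L_1,\dots,L_r)$.

By (1.2.2), $\Gamma$ vanishes on $U\times\widehat B$ for a dense open $U\subset\widetilde Y$. The kernel of $H^k(\widetilde Y)\to H^k(U)$ is a Hodge substructure with no part of type $(k,0)$. Hence the component of $[\Gamma]$ in $H^{k,0}(\widetilde Y)\otimes H^{0,k}(\widehat B)$ is zero.

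The Poincaré class is the sum of $\sum_a\alpha_a\wedge\bar\beta_a$ and its conjugate, where $(\alpha_a)$ is a basis of $H^{1,0}(B)$ and $(\bar\beta_a)$ is a basis of $H^{0,1}(\widehat B)$. So the component in question is
$$\pm\, k!\sum_{a_1<\dots<a_k}q^*\Omega_P(\alpha_{a_1},\dots,\alpha_{a_k})\wedge\bar\beta_{a_1}\wedge\dots\wedge\bar\beta_{a_k}.$$
Each of the holomorphic forms in this sum is therefore zero. ∎

**(1.3.2) Corollary.** *If $\dim B\geq k$, then the set of $y\in B^r$ with $P(D_y)=0$ has empty interior in the classical topology.*

*Proof:* Otherwise it is all of $B^r$, by (1.2.1) and Baire's theorem. Take $\alpha_1,\dots,\alpha_k$ linearly independent. The forms $\mathrm{pr}_{j_1}^*\alpha_1\wedge\dots\wedge \mathrm{pr}_{j_k}^*\alpha_k$ are then linearly independent. So $\Omega_P(\alpha_1,\dots,\alpha_k)\neq0$, which contradicts Lemma 1.3.1. ∎

### (1.4) The locus of a relation

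Let $\mathcal A_g$ be the fine moduli space of principally polarized abelian varieties with symplectic level 4 structure. Let $M\to\mathcal A_g$ be the $r$-th fiber power of the universal abelian scheme. These spaces, the dual abelian scheme and the Poincaré bundle are defined over $\overline{\mathbb Q}$.

We write points of $M$ as $p=(A,x)$ with $x\in A^r$, and we put
$$M_P=\{(A,x)\in M\ ;\ P(D_x)=0\}.$$

**(1.4.1) Lemma.** *If $p\in M_P$, then $M_P$ contains the smallest closed subvariety $Z\subset M$ which is defined over $\overline{\mathbb Q}$ and contains $p$.*

*Proof:* The set $M_P$ is stable under $\mathrm{Aut}(\mathbb C/\overline{\mathbb Q})$. The orbit of $p$ is the complement in $Z$ of countably many proper closed subvarieties. Now apply (1.2.1) and Baire's theorem. ∎

**(1.4.2) Definition.** A point $p=(A,x)$ is *admissible* if $A$ is Hodge generic and $x_1,\dots,x_r$ are linearly independent in $A\otimes\mathbb Q$.

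If a subvariety $Z\subset M$ is smooth at $p$, we denote its vertical tangent space by
$$K_p(Z)=T_pZ\cap(\mathrm{Lie}\,A)^r .$$
Both theorems of the introduction will follow from the next statement, which is proved in Section 2.

**(1.4.3) Theorem.** *Let $Z\subset M$ be an irreducible closed subvariety of dimension at least $c$, smooth at an admissible point $p=(A,x)$. Assume that there is a subspace $L\subset\mathrm{Lie}\,A$ of codimension $k$ such that $K_p(Z)\cap L^r=0$. Then $Z$ is not contained in $M_P$.*

## 2. Splitting off a fixed factor.

### (2.1) Reminder on the uniformization

Let $\mathfrak H_g\subset\mathrm{Sym}_g(\mathbb C)$ be the Siegel upper half space, and put $A_\tau=\mathbb C^g/(\tau\mathbb Z^g+\mathbb Z^g)$. The universal covering of $M$ is
$$u:\mathfrak X=\mathfrak H_g\times\mathrm{Mat}_{g\times r}(\mathbb C)\longrightarrow M .$$
It sends $(\tau,z)$ to $A_\tau$ with the $r$ points given by the columns of $z$.

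An element $\gamma=\begin{pmatrix}\mathsf a&\mathsf b\\ \mathsf c&\mathsf d\end{pmatrix}$ of $Sp_{2g}(\mathbb R)$ acts on $\mathfrak X$ by
$$\gamma(\tau,z)=\bigl((\mathsf a\tau+\mathsf b)(\mathsf c\tau+\mathsf d)^{-1},\ J_\gamma(\tau)z\bigr),\qquad J_\gamma(\tau)={}^t(\mathsf c\tau+\mathsf d)^{-1}. \tag{2.1.1}$$
We have the identity of $g\times 2g$ matrices $J_\gamma(\tau)\,(\tau,I)=(\gamma\tau,I)\,{}^t\gamma^{-1}$. It has the following consequence.

(2.1.2) If $\gamma$ is rational and $n\ge1$ is a common denominator of its entries, then $nJ_\gamma(\tau)$ induces an isogeny $A_\tau\to A_{\gamma\tau}$.

Let $\Phi(\tau,z)$ consist of the first $k$ rows of $\tau$ and the first $k$ rows of $z$. This is a linear projection
$$\Phi:\mathfrak X\to \mathrm{Sym}_k\times\mathrm{Mat}_{k\times(g-k)}\times\mathrm{Mat}_{k\times r}=\mathbb C^c .$$
Indeed, $k(k+1)/2+k(g-k)+kr=c$. We put $\Phi_\gamma=\Phi\circ\gamma$.

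### (2.2) Reminder on the Ax–Schanuel theorem

The variety $M$ is a connected mixed Shimura variety of Kuga type. Its group is
$$G=H^r\rtimes GSp(H),\qquad H=\mathbb Q^{2g}.$$
A *weakly special* subvariety of $M$ is the image of an orbit $N(\mathbb R)^+\tilde y$. Here $(Q,\mathcal Y^+)$ is a connected mixed Shimura subdatum, $N$ is a normal $\mathbb Q$-subgroup of $Q$, and $\tilde y\in\mathcal Y^+$.

For a subset $Y\subset\mathfrak X$ we denote by $Y^{\rm Zar}$ its Zariski closure in the affine space $\mathrm{Sym}_g\times\mathrm{Mat}_{g\times r}$. We use the following form of Gao's theorem [G1, Theorems 1.1 and 3.5].

**(2.2.1) Theorem.** *Let $Y\subset\mathfrak X$ be an irreducible closed analytic subset, and let $M_Y$ be the smallest weakly special subvariety containing $u(Y)$. Then*
$$\dim Y^{\rm Zar}+\dim u(Y)^{\rm Zar}\ \ge\ \dim Y+\dim M_Y .$$

The weakly special subvarieties through an admissible point are easy to describe.

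**(2.2.2) Lemma.** *A weakly special subvariety containing an admissible point is either equal to $M$ or contained in a fiber of $M\to\mathcal A_g$.*

*Proof:* Let $(A,x)$ be the admissible point, and let $Q$, $N$ be as above. The group $Q$ contains the Mumford–Tate group of a lift of $(A,x)$.

We first show that $Q=G$. Since $A$ is Hodge generic, $Q$ maps onto $GSp(H)$. Therefore $Q\cap H^r$ is stable under $GSp(H)$, and it equals $H\otimes W$ for a subspace $W\subset\mathbb Q^r$.

Suppose that $W\ne\mathbb Q^r$. Choose a nonzero integral linear form $(n_1,\dots,n_r)$ vanishing on $W$. It induces a homomorphism $G\to H\rtimes GSp(H)$. The image of $Q$ meets $H$ trivially, so it is a Levi subgroup, conjugate to $GSp(H)$ by an element of $H$. Hence the rational mixed Hodge structure attached to the point $\sum n_jx_j\in A$ splits. This point is then torsion, contrary to admissibility. So $Q=G$.

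Thus $N$ is normal in $G$, and its image in $GSp(H)$ either is central or contains $Sp(H)$. In the first case $N(\mathbb R)^+$ acts trivially on $\mathfrak H_g$, and the orbit lies in a fiber. In the second case, taking commutators with $H^r$ shows that $N\supset H^r$. Then $N\supset H^r\rtimes Sp(H)$, and the orbit is $\mathfrak X$. ∎

### (2.3) Real splittings

Let $Z$, $p$, $L$ be as in Theorem 1.4.3. Choose a lift $\tilde p=(\tau_0,z_0)$ of $p$, so that $L\subset\mathbb C^g$. Put $\widetilde Z=u^{-1}(Z)$. Near $\tilde p$ this is a manifold of dimension $\dim Z$.

The group $Sp_{2g}(\mathbb R)$ is transitive on $\mathfrak H_g$. The stabilizer of $iI_g$ acts on $\mathbb C^g$ through the full unitary group, which is transitive on the subspaces of a given dimension. So we can choose $\gamma_0\in Sp_{2g}(\mathbb R)$ such that
$$\gamma_0\tau_0=iI_g,\qquad J_{\gamma_0}(\tau_0)L=\{0\}^k\times\mathbb C^{g-k}. \tag{2.3.1}$$
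Then $\Phi_{\gamma_0}(\tilde p)=(iI_k,0,y_0)$ for some $y_0\in\mathrm{Mat}_{k\times r}$. Let $F\subset\mathfrak X$ be the fiber of $\Phi_{\gamma_0}$ through $\tilde p$.

**(2.3.2) Proposition.** *The dimension of $\widetilde Z\cap F$ at $\tilde p$ is $\dim Z-c$.*

*Proof:* It is at least $\dim Z-c$, because $F$ is given by $c$ equations. For the other inequality, let $Y$ be an irreducible component of $\widetilde Z\cap F$ through $\tilde p$. By Lemma 2.2.2 there are two cases.

Suppose that $M_Y=M$. The action (2.1.1) is given by rational functions, and $\gamma_0F$ lies in an affine subspace of codimension $c$. So $\dim Y^{\rm Zar}\le\dim M-c$. Also $u(Y)^{\rm Zar}\subset Z$. Theorem 2.2.1 gives
$$\dim Y\le(\dim M-c)+\dim Z-\dim M=\dim Z-c .$$

Suppose that $M_Y$ lies in a fiber of $M\to\mathcal A_g$. As $Y$ is connected, $\tau=\tau_0$ on $Y$. By (2.3.1),
$$Y\subset\widetilde Z\cap\bigl(\{\tau_0\}\times(z_0+L^r)\bigr).$$
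The tangent spaces at $\tilde p$ of these two manifolds meet in $K_p(Z)\cap L^r=0$. So $Y$ is a point, and $\dim Y=0\le\dim Z-c$. ∎

### (2.4) Rational splittings

Put $B=(\mathbb C/\mathbb Z[i])^k$, the abelian variety with period matrix $iI_k$.

**(2.4.1) Proposition.** *There is a nonempty subset $O\subset B^r$, open in the classical topology, with the following property. For each $y\in O$ there are a point $(A',x')\in Z$ and a homomorphism $f:A'\to B$ such that $f(x'_j)=y_j$ for all $j$.*

*Proof:* Choose small neighborhoods $V$ of $\gamma_0$ in the complex group $Sp_{2g}(\mathbb C)$ and $U$ of $\tilde p$ in $\widetilde Z$. Formula (2.1.1) then defines a holomorphic map of manifolds
$$\Psi:V\times U\to V\times\mathbb C^c,\qquad(\gamma,q)\mapsto(\gamma,\Phi_\gamma(q)).$$
By Proposition 2.3.2, its fiber at $(\gamma_0,\tilde p)$ has dimension $\dim(V\times U)-\dim(V\times\mathbb C^c)$. By the open mapping theorem [F, 3.10], the image of $\Psi$ contains a neighborhood of $(\gamma_0,(iI_k,0,y_0))$.

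The group $Sp_{2g}(\mathbb Q)$ is dense in $Sp_{2g}(\mathbb R)$. So there are a rational $\gamma$ and an open neighborhood $O'$ of $y_0$ such that
$$\{(iI_k,0)\}\times O'\subset\Phi_\gamma(U).$$
Let $n$ be a common denominator of the entries of $\gamma$, and let $O$ be the image of $nO'$ in $B^r$.

Given $y'\in O'$, choose $(\tau,z)\in U$ with $\Phi_\gamma(\tau,z)=(iI_k,0,y')$. The symmetric matrix $\gamma\tau$ is block diagonal, with blocks $iI_k$ and some $\tau'\in\mathfrak H_{g-k}$. Thus $A_{\gamma\tau}=B\times A_{\tau'}$. Let $f$ be the isogeny (2.1.2) followed by the projection to $B$. It sends the columns of $z$ to the columns of $ny'$. So $(A',x')=u(\tau,z)$ has the required property. ∎

*Proof of Theorem 1.4.3:* Suppose that $Z\subset M_P$. For $y\in O$ take $(A',x')$ and $f$ as in Proposition 2.4.1. By (1.1.1),
$$P(D_y)=\widehat f^{\,*}P(D_{x'})=0\quad\text{in } CH^k(\widehat B).$$
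This contradicts Corollary 1.3.2. ∎

## 3. The main theorems and their applications.

### (3.1) Homologically trivial divisors

Consider a relation $P=0$ between linearly independent classes in $\mathrm{Pic}^0$ of a Hodge generic abelian variety. We write this variety as $\widehat A$ and the classes as $D_{x_1},\dots,D_{x_r}$.

Hodge genericity, linear independence and the numbers $t$ are unchanged by isogenies and by passing to the dual. By (1.1.1), the relation persists if we replace $(A,x)$ by its image under an isogeny. So we may assume that $A$ is principally polarized. After a choice of level structure we get an admissible point $p=(A,x)\in M_P$.

Let $Z\subset M_P$ be the subvariety of Lemma 1.4.1. It is irreducible of dimension $t(A,x)$, and the closure $S$ of its image in $\mathcal A_g$ has dimension $t(A)$. Since $p$ is generic in $Z$ over $\overline{\mathbb Q}$, the variety $Z$ and the morphism $Z\to S$ are smooth at $p$. Hence
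$$d:=\dim K_p(Z)=t(A,x)-t(A).$$

*Proof of Theorem 0.2.1 for classes in $\mathrm{Pic}^0$:* Cut $Z$ near $p$ by $d$ algebraic equations whose differentials are independent on $K_p(Z)$. Let $Z'$ be the closure of the component through $p$. It is smooth at $p$, it has dimension $t(A)\geq c$, and $K_p(Z')=0$. Since $Z'\subset M_P$, this contradicts Theorem 1.4.3. ∎

*Proof of Theorem 0.2.2:* Here $r=1$ and $P=X_1^k$. The fiber of $Z$ through $p$ is a subvariety of $A$ with tangent space $K_p(Z)$ at $x$. By Lemma 1.3.1, all the forms $\alpha_1\wedge\dots\wedge\alpha_k$ vanish on $K_p(Z)$, so $d<k$. A general subspace $L\subset \mathrm{Lie}\,A$ of codimension $k$ therefore meets $K_p(Z)$ trivially. Theorem 1.4.3 now gives $\dim Z<c(g,k,1)$. ∎

### (3.2) Arbitrary divisors

Let $CH^m_{(m)}(A)\subset CH^m(A)$ be the subspace on which $[n]^*$ acts by $n^m$ for all $n$. It contains all products of $m$ classes from $\mathrm{Pic}^0(A)$. We need the following case of the hard Lefschetz theorem for Chow groups of abelian varieties [K], [Be2].

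(3.2.1) If $\theta$ is symmetric and ample and $0\le m\le g$, then multiplication by $\theta^{g-m}$ is injective on $CH^m_{(m)}(A)$.

*End of the proof of Theorem 0.2.1:* Suppose that the $D_j$ do not all lie in $\mathrm{Pic}^0(A)\otimes\mathbb Q$. The Néron–Severi group of $A$ has rank one. After a change of basis, $D_1$ is ample and $D_2,\dots,D_r\in\mathrm{Pic}^0(A)$. Translations act trivially on $\mathrm{Pic}^0(A)$, so after a translation we may assume that $D_1=\theta$ is symmetric.

A relation of degree $k$ has the form
$$\sum_{j=0}^k\theta^j\,P_j(D_2,\dots,D_r)=0,\qquad\deg P_j=k-j .$$
The map $[n]^*$ multiplies the $j$-th term by $n^{k+j}$, so each term vanishes. Since $j\le g-(k-j)$, statement (3.2.1) gives $P_j(D_2,\dots,D_r)=0$.

In particular the constant $P_k$ is zero. The function $c(g,k,r)$ is increasing in $r$ and in $k\le g$. So the case treated in (3.1) shows that the other polynomials $P_j$ are zero as well. ∎

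*Proof of Corollary 0.2.3:* For $g=k+h$ we have
$$\frac{g(g+1)}2-c(g,k,r)=\frac{h(h+1)}2-kr. \tag{3.2.2}$$
Part (a) is thus Theorem 0.2.1 with $r=1$. Its hypothesis holds if $h\ge k$, and also if $h\ge\sqrt{2k}$.

For (b), a very general point $D$ of such a subvariety of dimension $e$ is non-torsion, and $t(A,D)\ge g(g+1)/2+e$. Apply Theorem 0.2.2 and (3.2.2).

For (c), the given classes span a space of dimension $r\le k$. Their product is a nonzero polynomial of degree $k$ in a basis of this space, and Theorem 0.2.1 applies. ∎

### (3.3) Jacobians, Prym varieties and zero-cycles

A very general Jacobian of genus $g\geq2$ is Hodge generic and has $t=3g-3$.

Consider also the Prym varieties of dimension $g\ge5$ of étale double covers. They form an irreducible family with $3g$ moduli, whose closure contains the Jacobians, see [Be3]. So a very general one is Hodge generic and has $t=3g$.

Since $c(g,2,r)=2g+2r-1$ and $c(g,3,1)=3g$, Theorem 0.2.1 gives:

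**(3.3.1) Corollary.** *(a) On a very general Jacobian of genus $g\ge 2r+2$, any $r$ linearly independent divisor classes satisfy no quadratic relation. In particular, for all $g\ge4$ a divisor class with $D^2=0$ is torsion.*

*(b) On a very general Prym variety of dimension $g\ge5$, a divisor class with $D^3=0$ is torsion.*

These results can be restated for zero-cycles. We denote the Pontryagin product by $*$.

**(3.3.2) Corollary.** *(a) Let $A$ be very general of dimension $k+h$, with $h\geq 0$ and $h(h+1)\ge2k$. If $x\in A$ is non-torsion, then $(\{x\}-\{0\})^{*k}\ne0$ in $CH_0(A)$.*

*(b) Let $C$ be a very general curve of genus $g$, and let $a,b\in\mathrm{Pic}^0(C)$ be non-torsion. In $CH_0(C\times C)$ we have $a\times a\ne0$ if $g\geq4$, and $a\times b\neq 0$ if $g\ge6$.*

*Proof:* (a) The Fourier transform [Be1] sends this cycle to $(e^{D_x}-1)^k$, which is $D_x^k$ times a unit of $CH^\bullet(\widehat A)$. Apply Corollary 0.2.3(a) to $\widehat A$.

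(b) Let $J$ be the Jacobian of $C$. The product of the two Poincaré classes on $C\times C\times\widehat J$ is a correspondence which sends $a\times b$ to $D_aD_b$. Apply Corollary 3.3.1(a) with $r\le 2$. ∎

### (3.4) Sharpness for squares

Let $C$ be a curve with Jacobian $J$ and a base point $w$. The map $x\mapsto D_{x-w}^2$ is induced by a correspondence from $C$ to $\widehat J$, namely the square of the Poincaré class. Therefore
$$\sum n_ix_i\sim0\ \text{ on } C\quad\Longrightarrow\quad\sum n_iD^2_{x_i-w}=0 . \tag{3.4.1}$$

**(3.4.2) Example.** Let $C$ be a very general hyperelliptic curve of genus $g\ge2$. Let $\iota$ be its involution, $w$ a Weierstrass point, and $x$ a very general point. From $x+\iota x\sim2w$ we get $D_{x-w}^2=0$.

The class $x-w$ is non-torsion. The Jacobian is Hodge generic, because the hyperelliptic monodromy group is Zariski dense in $Sp_{2g}$ [A]. The pair depends on $2g=c(g,2,1)-1$ parameters. So Theorem 0.2.2 is optimal for $k=2$ and every $g\geq2$.

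**(3.4.3) Example.** Let $C$ be a very general plane quartic, so that $J$ is a very general abelian threefold. Let $w$ be a flex. Projection from the fourth point of the flex line is a map of degree 3 having $3w$ as a fiber. It has another ramified fiber $2x+y$.

Then $y-w\sim-2(x-w)$, and (3.4.1) gives $6D^2_{x-w}=0$. The class $x-w$ is non-torsion. Indeed, curves of genus 3 carrying a function with a single zero and a single pole depend on at most 5 moduli. So for $k=2$ the condition $g\ge4$ in Corollary 0.2.3(a) cannot be weakened.
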